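\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ev}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sn}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}

\begin{document}
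\title{Stable Point Singularities of the 3D Euler Equations\\ with Smooth Vorticity in a Trihedral Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional incompressible Euler equations in a trihedral cone whose dihedral angles are slightly less than $\pi/2$. We find an open set of smooth, compactly supported initial vorticities, with no symmetry imposed, whose solutions develop an isolated singularity at the vertex. The blow-up time $T$ is that of an explicit ODE. The solution remains regular away from the vertex up to time $T$, and near the vertex
\[
|\omega(t,x)|\asymp\big(T-t+|x|^{b}\,|\log|x||^{-b'}\big)^{-1}
\]
with exponents $b,b'>0$ that depend only on the angle.

The proof is not computer-assisted. In a logarithmic radial variable, the boundary of the collapsing region moves as a front of Fisher--KPP type, and the logarithmic factor above is the Bramson delay of this front.
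\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega_\beta\subset\mathbb R^3$ be the convex cone bounded by three planes through the origin that meet pairwise at the dihedral angle $\beta$. We consider
\begin{equation}\label{eq:Euler}
\partial_tU+U\cdot\nabla U+\nabla p=0,\qquad \dv U=0,\qquad U\cdot n|_{\partial\Omega_\beta}=0,
\end{equation}
and write $\omega=\curl U$. By a solution we mean one with finite energy and Lipschitz velocity, locally uniformly in time. The standard energy estimate shows that it is unique.

In an acute planar sector, the Euler flow is global, and Choi \cite{C} determined exactly how much H\"older regularity the corner allows. In three dimensions, a corner can force blow-up. If $U$ is $C^1$ up to the vertex, then $\omega(t,0)$ is orthogonal to the axis of the cone, and the three edges are eigendirections of $\nabla U(t,0)$. For $\beta\ne\pi/2$, the eigenvalues are determined by $\omega(t,0)$ and solve the restricted Euler system of Vieillefosse \cite{V},
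\begin{equation}\label{eq:RE}
\dot\lambda_i=-\lambda_i^2+\tfrac13(\lambda_1^2+\lambda_2^2+\lambda_3^2),\qquad \lambda_1+\lambda_2+\lambda_3=0;
\end{equation}
see Section \ref{sec:lwp}. Elgindi and Jeong \cite{EJO} discovered this closure in one particular cone and deduced finite-time blow-up.

Such an argument bounds the lifespan from above. It does not show that the solution survives until the ODE blows up, and it says nothing about the place or the shape of the first singularity. We answer these questions for an open set of data when $\beta$ is slightly less than $\pi/2$.

\subsection{Stable blow-up at the vertex}

\begin{thmA}
There exist $\beta_0<\pi/2$ and $\gamma\in(0,1)$ with the following property. For each $\beta\in(\beta_0,\pi/2)$ there are exponents
\[
b=\tfrac3{2\pi}\big(\tfrac\pi2-\beta\big)+O\big((\tfrac\pi2-\beta)^2\big),\qquad b'=\tfrac34+O\big(\tfrac\pi2-\beta\big),
\]
numbers $\eta_0,r_0,\alpha>0$, and a divergence-free $\omega^*\in C_c^\infty(\overline{\Omega_\beta}\cap B_1)$ whose value at $0$ is orthogonal to the axis, such that the following holds.

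Let $\omega_0$ be any divergence-free field on $\overline{\Omega_\beta}$, supported in $B_1$, with $\omega_0(0)$ orthogonal to the axis and $\|\omega_0-\omega^*\|_{C^\gamma}<\eta_0$. Then the corresponding solution of \eqref{eq:RE} has a finite lifespan $T$, and \eqref{eq:Euler} has a solution on $[0,T)$ with initial vorticity $\omega_0$. With $\tau(x)=|x|^b\,|\log|x||^{-b'}$, this solution has the following properties.
\begin{enumerate}
\item[(i)] For $|x|\le r_0$ and $0\le t<T$,
\[
|\omega(t,x)|\asymp|\nabla U(t,x)|\asymp\frac1{T-t+\tau(x)}.
\]
\item[(ii)] On each compact subset of $\overline{\Omega_\beta}\setminus\{0\}$, the field $\nabla U(t)$ is bounded in $C^\alpha$ uniformly for $t<T$.
\item[(iii)] If $t\to T$ and $x\to0$ with $\tau(x)/(T-t)\to0$, then $(T-t)\nabla U(t,x)$ converges to a matrix with eigenvalues $1,1,-2$ along the edges.
\end{enumerate}
\end{thmA}

\begin{remark}
The perturbations have no symmetry. The condition on $\omega_0(0)$ is necessary for the velocity to be $C^1$ at the vertex. The blow-up is of Type I, and because $b'>0$ its spatial scale is not a pure power of $T-t$.
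\end{remark}

\begin{remark}
As in \cite{C,EJO}, the smoothness of the data refers to the vorticity. The velocity is $C^{1,\alpha}$ up to the edges and the vertex, and we claim no more regularity there. The corner is essential to the proof, and so is the smallness of $\pi/2-\beta$.
\end{remark}

\subsection{The front equation}

We outline the proof. Let $\eps\approx\pi/2-\beta$. A vorticity of size $\eps$ produces a strain of size one, because the Biot--Savart law is nearly resonant at the vertex. This strain varies on the slow scale $X=(6\eps/\pi)\log(1/|x|)$. In the time variable $s=\log(T/(T-t))$, the normalized vorticity amplitude $V(X,s)$ satisfies, to leading order,
\begin{equation}\label{eq:model}
\partial_sV=(\cA V-1)V,\qquad \cA V(X)=\int_{-\infty}^Xe^{-(X-X')}V(X')\,dX'.
\end{equation}
The state $V=1$ is the ODE blow-up, and $V=0$ describes the scales that stay regular. The first state is unstable and is invaded by the second. A perturbation $e^{-aX}$ of $V=1$ grows at the rate $1/(1-a)$, so it travels with speed $1/(a(1-a))$. Smooth data select the minimal speed $4$, attained at $a=1/2$. This is a \emph{pulled} front.

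There are two main difficulties. First, the Biot--Savart law is also nearly resonant along the three edges, where the error in \eqref{eq:model} is not small. We isolate a triangular structure that keeps these errors from feeding back.

Second, a pulled front is only marginally stable, and the Euler equations have no comparison principle. Errors of relative size $\eps$ ahead of the front therefore cannot be treated as perturbations for all time. In that region we use the exact linearized Euler operator, which commutes with dilations, and a reflection argument for its Green's function. We use comparison for \eqref{eq:model} only within a bounded distance of the front and behind it.

\subsection{Previous results}

\subsubsection*{Domains with corners}
Elgindi and Jeong developed the theory of scale-invariant solutions \cite{EJS} and proved blow-up in corner domains for the Boussinesq system \cite{EJB} and the axisymmetric Euler equations \cite{EJA}. The closest work to ours is \cite{EJO}. It treats the cone $\{0<x_3<x_2<x_1\}$ and proves blow-up under explicit conditions on $\omega_0(0)$, without determining the first blow-up time or the singular set. The regularity thresholds in planar sectors are found in \cite{C} for H\"older spaces and in \cite{Gu} for Sobolev spaces. Second-order estimates for the Neumann problem in non-obtuse polyhedra are proved in \cite{EL}. We need estimates that are uniform as $\beta\to\pi/2$, and we derive them directly.

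\subsubsection*{Other singularities of the Euler equations}
Elgindi \cite{E} constructed axisymmetric singularities with $C^{\alpha}$ vorticity. See \cite{EGM} for their stability and \cite{Ch,SWZZ,Sh} for the range $\alpha<1/3$. Chen and Hou \cite{CH} gave a computer-assisted proof of blow-up from smooth axisymmetric data in a cylinder. Blow-up from particular smooth data without boundary was recently obtained by iterative constructions, by OpenAI on $\mathbb R^3$ (see the exposition \cite{Z}) and in \cite{ABC} on $\mathbb T^3$. To our knowledge, Theorem A is the first result that determines the time, place and pointwise size of an Euler singularity for an open set of smooth vorticities outside any symmetry class.

Our extraction of a leading term from the Biot--Savart law follows Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{E}. In \cite{E}, the slow radial variable comes from the roughness of the data. Here it comes from the domain.

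\subsubsection*{Pulled fronts}
The logarithmic delay for the Fisher--KPP equation is due to Bramson \cite{B}. Its explanation by a heat equation with an absorbing boundary, which underlies Lemma \ref{lem:ahead}, comes from \cite{EvS,HNRR}. Avery and Scheel \cite{AS} proved the selection of pulled fronts for parabolic equations without a comparison principle. We do not use these results in the proofs.

\subsection{Organization}
\begin{itemize}
\item Section \ref{sec:BS} contains the estimates for the Biot--Savart law.
\item Section \ref{sec:lwp} treats local existence and the ODE at the vertex.
\item Section \ref{sec:lin} analyzes the linearization at the ODE blow-up.
\item Section \ref{sec:nonlin} contains the nonlinear estimates, and Section \ref{sec:end} proves Theorem A.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item We write $O=(0,\infty)^3$ and $\one=(1,1,1)$. The $k$-th edge is the positive $x_k$-axis. The distance to the three edges is $d(x)$, and the distance to the two edges other than the $k$-th is $d^k(x)$.
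\item The parameter $\eps>0$ is defined by $\cos\beta=\eps/(1+2\eps)$, and $\kappa=6\eps/\pi$. A function of $X$ is also regarded as a function of $\rho=|x|$ through $X=-\kappa\log\rho$.
\item A vector $\lambda$ is identified with the matrix $\diag\lambda$ when it represents a strain. We set $(\nabla u)_{ij}=\partial_ju_i$.
\item Constants in $\lesssim$ and $O(\cdot)$ are absolute unless indicated. The small exponent $\gamma$ and the constants $S,\theta,\nu$ introduced below are absolute, and $\eps$ is small in terms of them.
\end{itemize}

\section{The Biot--Savart law on the cone}\label{sec:BS}

\subsection{Reduction to the octant}

Let $g=I+\eps\one\one^T$. Up to a rotation, $g^{1/2}$ maps $O$ onto $\Omega_\beta$, and $\one$ spans the axis. Put
\[
u=g^{-1/2}\,U\circ g^{1/2},\qquad G=\nabla u,\qquad w=\eps^{-1}\curl(gu)=\eps^{-1}(\det g)^{1/2}g^{-1/2}\,\omega\circ g^{1/2}.
\]
The Euler equations become
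\begin{equation}\label{eq:oct}
\partial_tw+u\cdot\nabla w=Gw,\qquad \curl u=\eps f,\quad f=w-JG,\qquad \dv u=0,\qquad u_i|_{x_i=0}=0,
\end{equation}
where $JG=(G^T\one)\times\one$. We also set $\cL v=\frac13\one\times v$. Then
\[
J\lambda=(\lambda_2-\lambda_3,\lambda_3-\lambda_1,\lambda_1-\lambda_2),\qquad \cL J\lambda=\lambda\ \text{ if }\lambda\perp\one,\qquad J\cL v=v\ \text{ if }v\perp\one.
\]

Extend $f$ to a field $\tilde f$ on $\mathbb R^3$ by making $f_i$ even in $x_i$ and odd in the other two variables. Let $\cR f=\nabla\curl(-\Delta)^{-1}\tilde f|_O$. This is a Calder\'on--Zygmund operator, whose kernel we denote by $\Gamma$. For bounded, compactly supported $w$, the equation
\begin{equation}\label{eq:G}
G=\eps\cR(w-JG)
\end{equation}
is solved by contraction in $L^{6/5}\cap L^{12}$. Then $u=\eps\curl(-\Delta)^{-1}\tilde f$ belongs to $L^2$. If $\dv w=0$ in $O$, then $\dv\tilde f=0$ in $\mathbb R^3$, so $u$ solves the div-curl system in \eqref{eq:oct}.

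\subsection{The resonance at the vertex}

Let $|F|_\rho$ be the $L^{12}$ mean of $F$ over the shell $O\cap\{\rho<|x|<2\rho\}$. For a positive weight $m$, put $|F|_m=\sup_\rho|F|_\rho/m(\rho)$. We call $m$ \emph{admissible} if $e^{0.7X}m$ is nondecreasing in $X$ and $m(\rho')\le m(\rho)\max\{\rho/\rho',\rho'/\rho\}^{1/2}$. We call it \emph{slow} if $|\partial_X\log m|\le0.7$. Slow weights are admissible. Define the angular average $\av f$ by
\[
\av f_k(\rho)=3\int_{S^2\cap O}f_k(\rho y)\,y_iy_j\,dS(y),\qquad\{i,j,k\}=\{1,2,3\}.
\]
It fixes constant vectors.

\begin{lemma}\label{lem:vertex}
There is a linear operator $\cB$, commuting with dilations, such that $G=\cB w$ solves \eqref{eq:G} for bounded, compactly supported $w$, and $\cB v=\cL v$ for constant $v\perp\one$. One has $\cB w=\Lambda(X)+G'$ with $\Lambda$ diagonal, and for admissible $m$,
\[
|\Lambda|\lesssim m|w|_m,\qquad |\Lambda-\cA\cL\av w|\lesssim\eps m|w|_m,\qquad |G'|_m\lesssim\eps|w|_m.
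\]
For slow $m$, the functions $\Lambda$ and $\cA\cL\av w$ vary by $O((h+\eps)m|w|_m)$ on $X$-intervals of length $h\le1$.
\end{lemma}

\begin{proof}
Set $\Lambda(\rho)=\eps\int_{|y|>\rho}\Gamma(-y)\tilde f(y)\,dy$ and $\cR_0f=\cR f-\Lambda/\eps$. We use the $L^{12}$ bound for $\cR$ on neighboring shells, $|\Gamma(x-y)|\lesssim|x|^{-3}$ on inner shells, and $|\Gamma(x-y)-\Gamma(-y)|\lesssim|x||y|^{-4}$ on outer shells. This gives
\[
|\cR_0f|_\rho\lesssim\sum_{j\in\mathbb Z}2^{-|j|}|f|_{2^j\rho},\qquad\text{hence}\qquad|\cR_0f|_m\lesssim|f|_m.
\]
By parity, $\Lambda$ is diagonal. The Biot--Savart formula gives
\[
\Lambda_1=\frac{6\eps}\pi\int_{O\cap\{|y|>\rho\}}\frac{f_3y_1y_2-f_2y_1y_3}{|y|^5}\,dy,
\]
and cyclically. Thus $\partial_X\Lambda=\cL\av f$. Since $f=w-J\Lambda-JG'$ with $G'=\eps\cR_0f$, we obtain
\begin{equation}\label{eq:system}
\Lambda=\cA\cL\av{w-JG'},\qquad G'=\eps\cR_0(w-J\Lambda-JG').
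\end{equation}
Summing over dyadic shells gives $|\cA\av F|\lesssim m|F|_m$. Hence \eqref{eq:system} is a contraction for $G'$ in every norm $|\cdot|_m$, and we use it to define $\cB$. The definition does not depend on $m$, because sums of admissible weights are admissible. The $L^{12}$ solution of \eqref{eq:G} has finite norm for the weight $1+\rho^{-1/4}$, so it equals $\cB w$. For a constant $v\perp\one$, the pair $(\Lambda,G')=(\cL v,0)$ solves \eqref{eq:system}. The last assertion follows from $\partial_X\cA F=F-\cA F$.
\end{proof}

\subsection{The resonance along the edges}

For $x,y\in O$, write $h=|x-y|$, $\rho=\max\{|x|,|y|\}$, $d=\min\{d(x),d(y)\}$ and $d^k=\min\{d^k(x),d^k(y)\}$. Define
\[
\varpi(x,y)=\Big(\frac hd\Big)^\gamma\Big(\frac d\rho\Big)^\eps,\qquad\varpi_k(x,y)=\Big(\frac h\rho\Big)^\eps\Big(\frac\rho{d^k}\Big)^\gamma,
\]
\[
\sn F_m=\sup_{x\ne y}\frac{|F(x)-F(y)|}{m(|x|)\varpi(x,y)},\qquad \sn F^k_m=\sup_{x\ne y}\frac{|F(x)-F(y)|}{m(|x|)\varpi_k(x,y)},\qquad\sn w^\sharp_m=\max_k\sn{w_k}^k_m.
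\]
The last seminorm controls, near each edge, only the component of $w$ parallel to that edge.

Let $m$ be slow, and call $(x,y)$ a Whitney pair if $h\le d(x)/2$. Any two points are joined by a chain of $O(\log(2+h/d))$ Whitney pairs, so $\sn F_m$ is controlled by its restriction to Whitney pairs. Likewise, $\sn F^k_m$ is controlled by $\sn F_m$ together with its restriction to pairs with $h\le\rho/10$ in a conical neighborhood of the $k$-th edge. Summing $(\ell/\rho)^\eps$ over dyadic $\ell\le h$ gives
\begin{equation}\label{eq:chain}
\sn F^k_m\lesssim\eps^{-1}\sn F_m.
\end{equation}

\begin{lemma}\label{lem:edge}
Let $w$ be bounded and compactly supported, let $v\perp\one$ be constant, and let $m$ be slow. Put $N=|w-v|_m+\sn w_m+\sn w_m^\sharp$. Then
\begin{gather}
|G-\cL v|\lesssim Nm,\qquad\sn G_m\lesssim\eps N,\label{eq:edge1}\\
|G_{kj}|\lesssim(\eps N+\sn w_m)\,m\quad(j\ne k),\qquad\sn{G_{kj}}^k_m\lesssim\eps N+\sn w_m\quad(\text{all }j,k).\label{eq:edge2}
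\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{lem:vertex} gives $|f|_m\lesssim N$. By cyclic symmetry, we consider $x\in\overline O\setminus\{0\}$ with largest coordinate $x_3$. Write $\rho=|x|$, $m=m(\rho)$ and $x^*=(0,0,x_3)$. For $\ell\le\rho/20$, put
\[
B_j=O\cap B(x,2^j\ell),\qquad B=B_0,\qquad d_B=d(x)+\ell,\qquad\varpi(B)=(\ell/d_B)^\gamma(d_B/\rho)^\eps.
\]
Let $\osc(F,B)$ be the $L^2$ mean oscillation on $B$. Let $\varphi(r)$ and $G_r$ be the means of $f_3$ and $G$ over $O\cap B(x^*,r)$.

\step1 We first prove
\begin{equation}\label{eq:osc}
\osc(G,B)\lesssim\eps\Big(\mathcal E(B)+\frac\ell{d_B}|\varphi(d_B)|\Big),\qquad\mathcal E(B):=\sum_{j\ge0}2^{-j}\osc(f,B_j)+\frac\ell\rho Nm.
\end{equation}
The usual Calder\'on--Zygmund estimate reads
\begin{equation}\label{eq:CZ}
\osc(\cR F,B)\lesssim\sum_{j\ge0}2^{-j}|B_j|^{-1/2}\|F\|_{L^2(B_j)}.
\end{equation}
Let $c$ be the mean of $f$ on $B$. We subtract from $f$ the field $(c_1,c_2,0)$ restricted to $B(x,\rho/2)$. If $\ell\le d(x)/20$, we also subtract $(0,0,c_3)$ restricted to $B(x,d(x)/2)$.

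On these balls, the reflections of the two fields are the curls of explicit divergence-free fields. The first is $(0,0,c_1|y_2|-c_2|y_1|)$. The second is $c_3(0,|y_1|,0)$ if $x_1\le x_2$, and $-c_3(|y_2|,0,0)$ otherwise. Both have constant gradient in $O$. The image under $\cR$ of each subtracted field differs from the corresponding gradient by a harmonic function on the ball. Its oscillation on $B$ is therefore $O(|c|\ell/\rho)$ and $O(|c_3|\ell/d_B)$, respectively.

Apply \eqref{eq:CZ} to the remainder. Finally, compare $c$ with the mean of $f$ at scale $\rho$, which is $O(Nm)$, and $c_3$ with $\varphi(d_B)$, by telescoping. This proves \eqref{eq:osc}.

\step2 Next let $x=x^*$ and $\ell=r$, and subtract all of $c$ on $B(x,\rho/2)$. The reflection of $(0,0,1)$ is the curl of $(-\partial_2\phi,\partial_1\phi,0)$, where $\phi$ is the odd-odd extension of
\[
\pi^{-1}\Im\big(\xi^2\log(\xi/\rho)\big)+y_2^2/2,\qquad\xi=y_1+iy_2.
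\]
When $\xi$ is halved, the gradient of this field increases by $\frac{2\log2}\pi Z$, where $Z=\diag(1,-1,0)$. The argument of Step 1 now gives
\begin{equation}\label{eq:incr}
G_{r/2}-G_r=\frac{2\log2}\pi\,\eps\,\varphi(r)Z+O\big(\eps\,\mathcal E(O\cap B(x^*,r))\big).
\end{equation}

\step3 Fix $\ell_0>0$. Let $Q$ be the supremum of $\osc(G,B)/(m\varpi(B))$ over all centers and all $\ell\ge\ell_0\rho$. It is finite by Lemma \ref{lem:vertex}. For these balls,
\begin{equation}\label{eq:E}
\mathcal E(B)\lesssim(Q+\sn w_m)\,m\varpi(B)+Nm\ell/\rho,
\end{equation}
because $\varpi(B_j)\lesssim2^{j\gamma}\varpi(B)$ and the balls of radius larger than $\rho/20$ are controlled by $|f|_m$.

Put $p(r)=w_3(x^*)-(JG_r)_3$. The bound on $\sn w^\sharp_m$ gives $|\varphi(r)-p(r)|\lesssim Nm(r/\rho)^\eps$. Since $(JZ)_3=2$, \eqref{eq:incr} yields
\[
|p(r/2)|\le\Big(1-\frac{4\log2}\pi\eps\Big)|p(r)|+O\big(\eps(N+Q)m(r/\rho)^\eps\big),\qquad r\ge\ell_0\rho.
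\]
We have $|p(r)|\lesssim Nm$ for $r\approx\rho$. Since $4/\pi>1$, iteration gives
\begin{equation}\label{eq:phi}
|\varphi(r)|\lesssim(N+Q)\,m\,(r/\rho)^\eps.
\end{equation}
Inserting \eqref{eq:E} and \eqref{eq:phi} into \eqref{eq:osc}, we find $Q\lesssim\eps(N+Q)$. Hence $Q\lesssim\eps N$, uniformly in $\ell_0$. Campanato's telescoping argument on Whitney pairs gives $\sn G_m\lesssim\eps N$.

\step4 We have $|G(x)-G_{2d(x)}|\lesssim\eps Nm(d(x)/\rho)^\eps$. Sum \eqref{eq:incr} over the dyadic scales between $d(x)$ and $r$, where $d(x)\le r\lesssim\rho$. By \eqref{eq:E} and \eqref{eq:phi},
\[
G(x)-G_r=O\big(Nm(r/\rho)^\eps\big)\,Z+O\big((\eps N+\sn w_m)m(r/\rho)^\eps\big).
\]
For $r\approx\rho$, Lemma \ref{lem:vertex} gives $G_r=\Lambda+O(\eps Nm)$ and $|\Lambda-\cL v|\lesssim Nm$. This proves both pointwise bounds, since $Z$ is diagonal.

The third row of $Z$ vanishes. For a pair near the third edge with $d(x)/2<h\le\rho/10$, take $r\approx h$ at both points. The two means differ by $O(\eps Nm(h/\rho)^\eps)$. This gives the bound on $\sn{G_{3j}}^3_m$.
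\end{proof}

\section{Local well-posedness and the vertex equation}\label{sec:lwp}

Let $a\in[0.49,0.51]$ and $\nu\in(0,1/10)$; both will be fixed later. We use the slow weights
\begin{equation}\label{eq:weights}
m_1(z)=(1+z_+/4)e^{-az_+},\qquad m_2(z)=e^{\nu\min\{z,0\}},\qquad\mu=m_1m_2=\min\{m_1,m_2\}.
\end{equation}
In this section $z=X$, and $\|w\|=\sup|w|/m_2+\sn w_\mu$.

\begin{proposition}\label{prop:lwp}
Let $w_0$ be compactly supported and divergence-free, with $w_0(0)\perp\one$ and $\|w_0\|<\infty$. Then \eqref{eq:oct} has a solution with $\|w(t)\|$ bounded, on a time interval whose length depends only on $\eps$ and $\|w_0\|$. Moreover, $G(t,0)=\cL w(t,0)$, and $v(t)=w(t,0)\perp\one$ solves
\begin{equation}\label{eq:ODE}
\dot v_k=(\cL v)_k\,v_k.
\end{equation}
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\eps$. Chaining gives $|w-w(0)|\lesssim m_1\|w\|$. If $w(0)\perp\one$, we apply Lemma \ref{lem:edge} with $(v,m)=(w(0),m_1)$ and with $(0,m_2)$. We obtain $\sup|G|+\sn G_\mu\lesssim\|w\|$ and $G(0)=\cL w(0)$.

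Equation \eqref{eq:ODE} preserves the plane $v\perp\one$; let $v(t)$ be its solution with $v(0)=w_0(0)$. Consider the set of continuous $w$ on $[0,t_1]\times\overline O$ that are divergence-free and supported in a fixed large ball, and satisfy $w(t,0)=v(t)$ and $\|w(t)\|\le M$. We also impose a fixed H\"older modulus in time. This set is convex and compact in the uniform topology.

Given such a $w$, the velocity is Lipschitz and tangent to the faces. Its flow $\Phi_t$ preserves $O$ and volume. Define $\tilde w$ by $\tilde w(t,\Phi_t)=\nabla\Phi_t\,w_0$. It is divergence-free, and $\tilde w(t,0)=v(t)$. Along two trajectories $x(t),y(t)$,
\begin{equation}\label{eq:pair}
\frac d{dt}\big(\tilde w(x)-\tilde w(y)\big)=G(x)\big(\tilde w(x)-\tilde w(y)\big)+\big(G(x)-G(y)\big)\tilde w(y).
\end{equation}
The logarithmic derivatives of $m_2$, $\mu$ and $\varpi$ along trajectories are $O(M)$. Gr\"onwall's inequality thus gives $\|\tilde w(t)\|\le M$ for $M=2\|w_0\|$ and small $t_1$. The H\"older continuity of $\tilde w$ in space gives the required modulus in time.

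The map $w\mapsto\tilde w$ is continuous, by the $L^{12}$ continuity of $w\mapsto G$ and interpolation. Schauder's theorem provides a fixed point. As $O$ is simply connected and $u\in L^2$, it yields a solution of \eqref{eq:Euler}.
\end{proof}

With $v=J\lambda$, equation \eqref{eq:ODE} is \eqref{eq:RE}. It has the solution $\bar w/(1-t)$, where
\[
\bar w=(3,-3,0),\qquad A:=\cL\bar w=\diag(1,1,-2).
\]
Suppose that $|v(0)-\bar w|\le\eta\ll1$. The product $v_1v_2v_3$ is conserved, and $(3/v_1)'=-1-2v_3/v_1$. Hence $v_3=O(\eta v_1^{-2})$, the lifespan is $T=1+O(\eta)$, and $(T-t)v(t)=\bar w+O(\eta(T-t)^3)$.

From now on we use the time $s=\log(T/(T-t))$. We multiply $u$, $G$ and $w$ by $T-t$, keep their names, and leave $x$ unchanged. Write $w^0(s)=w(s,0)$, $A^0=\cL w^0$ and $\delta=w-w^0$. Then
\begin{equation}\label{eq:resc}
\partial_sw+u\cdot\nabla w=(G-1)w,\qquad\partial_s\delta+u\cdot\nabla\delta=(G-1)\delta+(\cB\delta)w^0,\qquad\cB\delta=G-A^0,
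\end{equation}
and $|w^0-\bar w|+|A^0-A|\lesssim\eta e^{-3s}$.

\section{The linearized equation}\label{sec:lin}

Let $\cT(s)$ be the solution operator of
\begin{equation}\label{eq:lin}
\partial_s\delta+Ax\cdot\nabla\delta=(A-1)\delta+(\cB\delta)\bar w.
\end{equation}
The free evolution is $E_s\delta=e^{s(A-1)}\delta(e^{-sA}\cdot)$. The map $e^{-sA}$ preserves volume and increases $|x|$ by at most a factor $e^{2s}$. For slow $m$, this gives
\[
|E_s\delta|_m\lesssim e^{6s/12+O(\eps s)}|\delta|_m\lesssim e^{0.6s}|\delta|_m.
\]
By Lemma \ref{lem:vertex} and Duhamel's formula, $\cT(s)$ is bounded for these norms, uniformly in $\eps$.

We identify each cell $\{j\le X<j+1\}$, $j\in\mathbb Z$, with the cell $j=0$ by dilation. Let $Y$ be the space of fields on this cell with norm $\|F\|_Y=\sup_\rho|F|_\rho$, where $F$ is extended by zero. We drop the subscript $Y$ below.

Fix a time step $S$. Since $\cT(S)$ commutes with dilations, it acts on $Y$-valued sequences by convolution with operators $\cT_j$. The weights $e^{-0.3X}$ and $e^{-0.7X}$ show that
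\[
\hat\cT(\xi)=\sum_je^{\xi j}\cT_j
\]
is analytic for $0.3<\Re\xi<0.7$. It describes the action of $\cT(S)$ on fields that are multiplied by $e^{-\xi}$ under $X\mapsto X+1$.

\begin{lemma}\label{lem:spec}
There is an absolute constant $S\ge1$ such that, for small $\eps$, there are real numbers
\[
a=\tfrac12+O(\eps),\qquad c=4+O(\eps),\qquad D=8+O(\eps)
\]
for which $M(k)=e^{-acS}\hat\cT(a+ik)$ has the following properties, with $k_0=1/20$.
\begin{enumerate}
\item[(a)] For $k_0\le|k|\le\pi$, one has $\|M(k)\|\le1/2$.
\item[(b)] For $|k|\le k_0$, there is a rank-one spectral projection $\Pi(k)$, with $\|\Pi\|+\|\Pi'\|\lesssim1$, such that
\[
M(k)\Pi(k)=e^{S(ick+\vartheta(k))}\Pi(k),\qquad\|M(k)^n(I-\Pi(k))\|\lesssim2^{-n}.
\]
Here $\vartheta(k)=-Dk^2+O(|k|^3)$ and $\Re\vartheta(k)\le-k^2$.
\item[(c)] The range of $\Pi_0:=\Pi(0)$ is spanned by a vector $\ev=e^{-aX}\bar w+O(\eps)$.
\end{enumerate}
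\end{lemma}

\begin{proof}
\textit{Step 1.} On $[0,S]$, we may replace $\cB$ by $\cA\cL\av\cdot$ with an error $O_S(\eps)$ in operator norm. Write $\Lambda=\cA\cL\av{\delta(s)}$. The third component of $\Lambda\bar w$ vanishes, and $e^{-sA}$ changes $X$ by $O(\eps S)$. By the last assertion of Lemma \ref{lem:vertex}, $E_s(\Lambda\bar w)=\Lambda\bar w+O_S(\eps)$. Thus, up to an error $O_S(\eps)$,
\[
\delta(s)=E_s\delta(0)+(3b_1,-3b_2,0),\qquad\partial_sb_1=\cA b_2+F_1,\qquad\partial_sb_2=\cA b_1+F_2.
\]
Here $b_i=b_i(X,s)$ vanishes at $s=0$, and $F=\cA\cL\av{E_s\delta(0)}=O(e^{0.6s})$. With $b_\pm=b_1\pm b_2$ and $F_\pm=F_1\pm F_2$,
\[
b_\pm(S)=\int_0^Se^{\pm(S-s)\cA}F_\pm(s)\,ds.
\]

\step2 Let $0.4\le\Re\xi\le0.6$ and $|\Im\xi|\le\pi$. The operator $\cA$ multiplies $e^{-(\xi+2\pi il)X}$ by $\sigma_l=1/(1-\xi-2\pi il)$. All $\sigma_l$ have positive real part, and $\Re\sigma_l<1/10$ for $l\ne0$. If $P_l$ are the corresponding Fourier projections, then
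\[
e^{\pm s\cA}=I\pm s\cA+\sum_l(e^{\pm s\sigma_l}-1\mp s\sigma_l)P_l,
\]
and the series converges absolutely in the supremum operator norm. Hence $e^{-s\cA}$ and $e^{s\cA}-e^{s\sigma_0}P_0$ are $O((1+s)^2e^{s/10})$. It follows that
\begin{equation}\label{eq:rank1}
\hat\cT(\xi)\delta=e^{S\sigma_0}\Big(\frac12\int_0^Se^{-s\sigma_0}P_0F_+(s)\,ds\Big)\bar w+\big(O(e^{0.7S})+O_S(\eps)\big)\|\delta\|.
\end{equation}
Also, $e^{s\sigma_0-\xi X}\bar w$ solves \eqref{eq:lin} up to $O_S(\eps)$. Therefore
\begin{equation}\label{eq:quasi}
\hat\cT(\xi)(e^{-\xi X}\bar w)=e^{S\sigma_0}e^{-\xi X}\bar w+O_S(\eps).
\end{equation}

\step3 If $|\xi-1/2|\le1/10$, then $\Re\sigma_0\ge5/3$. By \eqref{eq:rank1} and \eqref{eq:quasi}, $e^{-S\sigma_0}\hat\cT(\xi)$ lies within $O(e^{-S/2})+O_S(\eps)$ of a rank-one projection of bounded norm. Take $S$ large and then $\eps$ small. Then $\hat\cT(\xi)$ has a simple eigenvalue $e^{S\sigma(\xi)}$ with a bounded analytic Riesz projection. The $n$-th power of the complementary part is $O(4^{-n}|e^{nS\sigma_0}|)$.

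By \eqref{eq:quasi}, $\sigma(\xi)=1/(1-\xi)+O(\eps)$, and the eigenvector is $e^{-\xi X}\bar w+O(\eps)$. Cauchy's estimates give the same closeness for derivatives on smaller discs. The function $\sigma$ is real on the real axis. Hence $a\sigma'(a)=\sigma(a)$ has a real solution $a=1/2+O(\eps)$. Setting $c=\sigma'(a)$ and $D=\sigma''(a)/2$ proves (b) and (c).

For $k_0\le|k|\le\pi$ we have $\Re\sigma_0(a+ik)\le1.99$, whereas $ac=2+O(\eps)$. So \eqref{eq:rank1} gives (a) when $S$ is large.
\end{proof}

We now fix $S$, $a$, $c$ and $D$. Let $g_s(y)=(4\pi Ds)^{-1/2}e^{-y^2/4Ds}$. We enlarge $S$ if necessary so that $e^{-k_0^2S}\le1/2$. For $n\ge1$ and $s=nS$, the kernel $\mathcal U_j(n)=\frac1{2\pi}\int_{-\pi}^\pi e^{-ikj}M(k)^n\,dk$ satisfies
\begin{equation}\label{eq:kernel}
\mathcal U_j(n)=g_s(j-cs)\Pi_0+K_s(j-cs)+O(2^{-n}),\qquad\|K_s\|\lesssim s^{-1},\quad\|K_s'\|\lesssim s^{-3/2}.
\end{equation}
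Indeed, take for $K_s$ the inverse Fourier integral over $|k|\le k_0$ of
\begin{equation}\label{eq:symb}
e^{s\vartheta(k)}\Pi(k)-e^{-Dk^2s}\Pi_0=O(|k|e^{-k^2s/2}).
\end{equation}

\section{Nonlinear estimates}\label{sec:nonlin}

\subsection{Initial data and bootstrap assumptions}

For a large parameter $s_0$, define
\[
\Theta(s)=(1+s/s_0)^{-3/2},\qquad\zeta(s)=cs+a^{-1}\log\Theta(s),\qquad z=X-\zeta(s).
\]
The front is located at $z=0$. The weights \eqref{eq:weights} are now evaluated at this $z$, with $a$ from Lemma \ref{lem:spec} and $\nu=\theta/8$. The absolute constant $\theta\le1/100$ is fixed in Subsection \ref{ssec:window}.

Let $0\le\chi\le1$ be smooth, with $\chi=1$ for $X\le1/2$ and $\chi=0$ for $X\ge1$. Put
\[
\psi(X)=X_+e^{-X^2/4Ds_0},\qquad q^*=\chi+\tfrac18(1-\chi)\psi e^{-aX},\qquad w^*=\tfrac12\curl\big((1-q^*)\,\bar w\times x\big).
\]
As $x\to0$, the function $q^*$ and all its derivatives vanish faster than any power of $|x|$. Hence $w^*\in C_c^\infty(\overline O)$ and $w^*(0)=\bar w$. Moreover, $w^*=(1-q^*)\bar w+O(\eps|\partial_Xq^*|)$.

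We take any divergence-free $w_0$ supported in the unit ball, with $w_0(0)\perp\one$ and $\|w_0-w^*\|_{C^\gamma}\le\eta$. For $\eta$ sufficiently small, at $s=0$ we have
\begin{equation}\label{eq:init}
|\delta|\lesssim m_1,\qquad|w|\lesssim m_2,\qquad\sn w_\mu+\sn w^\sharp_\mu\lesssim\eps.
\end{equation}

Throughout this section we assume that, on an interval $[0,s^*]$,
\begin{equation}\label{eq:boot}
|\delta|_{m_1}+|w|_{m_2}\le C_1,\qquad\sn w_\mu\le\eps^{3/4},\qquad\sn w^\sharp_\mu\le1.
\end{equation}
The parameters are chosen in the order
\[
C_1,\qquad l_*\text{ large},\qquad s_0\text{ large},\qquad\eps\text{ small},\qquad\eta\text{ small},
\]
where $l_*$ is introduced in Subsection \ref{ssec:ahead}. The letter $C$ denotes constants that may depend on $C_1$, but not on the later parameters.

\subsection{Estimates along trajectories}

Lemma \ref{lem:edge}, applied with $(v,m)=(w^0,m_1)$ and with $(0,m_2)$, gives
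\begin{equation}\label{eq:Gb}
\begin{gathered}
|G-A^0|\le Cm_1,\qquad|G|\le Cm_2,\qquad\sn G_\mu\le C\eps,\\
|G_{kj}|\le C\eps^{3/4}\mu\quad(j\ne k),\qquad\sn{G_{kj}}^k_\mu\le C\eps^{3/4}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:traj}
On $[0,s^*]$ we have $|\delta|\le Cm_1$, $|w|\le Cm_2$, $\sn w_\mu\le C\eps$ and $\sn w^\sharp_\mu\le C\eps^{1/2}$.
\end{lemma}

\begin{proof}
Integrating $G_{ii}$ from the face $x_i=0$ gives $|u_i|\le Cm_2x_i$ and $|u_i|\le(3+C\mu)x_i$. Along a trajectory, $|dX/ds|\le C\eps$, so $-dz/ds\in[3.9,4.1]$ and $\int\mu\,ds\lesssim1$.

Let $P(s,s')$ be the propagator of $G-1$, or of one of the scalars $G_{kk}-1$, along the trajectory. Up to terms with integral at most $C$, the coefficient equals $A-1=\diag(0,0,-3)$ for $z\ge0$, and equals $-1$ for $z\le0$. Thus $|P(s,s')|\le Ce^{-s_-}$, where $s_-$ is the time spent in $\{z<0\}$ between $s'$ and $s$. Consequently,
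\begin{equation}\label{eq:P}
|P(s,s')|\,\mu(z(s'))\le Ce^{-(s-s')/2}\mu(z(s)).
\end{equation}
The equation for $\delta$ gives $|\delta|\le Cm_1$ for $z\ge0$. The equation for $w$ then gives $|w|\le Cm_2$ for $z\le0$.

Now take two trajectories $x(s)$ and $y(s)$. The logarithmic derivatives of $h$, $\rho$, $d$ and $d^k$ are bounded by a numerical constant plus $C\mu(z_x)+C\mu(z_y)$. For $h$, we integrate $G$ along the segment when $h\le\rho/2$, and use the bound on $u$ otherwise. We fix $\gamma\le1/12$ so small that this implies
\[
\varpi(s')\le Ce^{(s-s')/4}\varpi(s),\qquad\varpi_k(s')\le Ce^{(s-s')/4}\varpi_k(s)\qquad(s'\le s).
\]
The choice of $\gamma$ does not depend on $C_1$.

Write $\Delta F=F(x)-F(y)$. Then
\[
\frac d{ds}\Delta w=(G(x)-1)\Delta w+(\Delta G)\,w(y).
\]
The source is at most $C\eps\mu\varpi$. Duhamel's formula, \eqref{eq:init} and \eqref{eq:P} give $\sn w_\mu\le C\eps$.

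The $k$-th component of the same equation is
\[
\frac d{ds}\Delta w_k=(G_{kk}(x)-1)\Delta w_k+\sum_{j\ne k}G_{kj}(x)\Delta w_j+\sum_j(\Delta G_{kj})\,w_j(y).
\]
By \eqref{eq:chain} and \eqref{eq:boot}, $|\Delta w_j|\lesssim\eps^{-1/4}\mu\varpi_k$. By \eqref{eq:Gb}, the two sums are at most $C\eps^{1/2}\mu\varpi_k$. The same argument gives the last bound.
\end{proof}

We next compare the solution with the linear evolution. Put $s_n=nS$. Let $v_j(n)\in Y$ be the restriction of $e^{a(j-cs_n)}\delta(s_n)$ to the $j$-th cell. Define $r_j(n)$ in the same way from $\delta(s_n)-\cT(S)\delta(s_{n-1})$. Then, with $\mathcal U(0)$ the identity,
\begin{equation}\label{eq:duh}
v(n)=\mathcal U(n)*v(0)+\sum_{n'=1}^n\mathcal U(n-n')*r(n').
\end{equation}

\begin{lemma}\label{lem:rem}
For $0\le s'\le S$ and $s+s'\le s^*$,
\begin{equation}\label{eq:rem}
|\delta(s+s')-\cT(s')\delta(s)|_\rho\le Cm_1\tilde m^\gamma,\qquad\tilde m:=m_1+\eta e^{-3s}.
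\end{equation}
Moreover,
\begin{equation}\label{eq:source}
\sum_j(1+|j-\zeta(s_n)|)\,\|r_j(n)\|\le C\Theta(s_n).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:resc}, \eqref{eq:Gb} and Lemma \ref{lem:traj},
\[
\partial_s\delta+u\cdot\nabla\delta=(A-1)\delta+(\cB\delta)\bar w+O(Cm_1\tilde m).
\]
Integrate this along the flow of $u$ over a time at most $S$. Since $|u-Ax|\le C\tilde m|x|$, the backward trajectories of $u$ and $Ax$ from a point $x$ stay within $C\tilde m|x|$ of each other. Both remain at distance at least $d(x)/C$ from the edges.

The bounds on $\sn w_\mu$ and $\sn G_\mu$ show that replacing one trajectory by the other changes $\delta$ and $\cB\delta$ by at most $Cm_1(\tilde m|x|/d(x))^\gamma$. The function $(|x|/d(x))^\gamma$ has bounded shell norms, because $12\gamma<2$. So $\delta$ satisfies the integral form of \eqref{eq:lin} up to an error with shell norm at most $Cm_1\tilde m^\gamma$. This weight is slow, and Gr\"onwall's inequality proves \eqref{eq:rem}.

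We also need a crude bound on the tail. Apply Gr\"onwall's inequality to \eqref{eq:resc} along the flow of $u$, in the shell norm with weight $\min\{1,e^{-0.6X}\}$. We first truncate this weight from below and then remove the truncation. This gives
\[
|\delta(s)|_\rho\le C(s_0)\,e^{Cs}\min\{1,e^{-0.6X}\}.
\]
In particular, the sequences in \eqref{eq:duh} are summable.

Let $z_j=j-\zeta(s_n)$, so that $e^{a(j-cs_n)}=\Theta(s_n)e^{az_j}$. The term $m_1^{1+\gamma}$ in \eqref{eq:rem} contributes at most $C\Theta(s_n)e^{-\gamma|z_j|/4}$ to $\|r_j(n)\|$. The remaining term matters only for $z_j\ge0$. There it contributes at most
\[
\min\big\{C\eta^\gamma e^{-3\gamma s_n}(1+j),\ C(s_0)e^{Cs_n-j/20}\big\}.
\]
Split the sum at $j\approx C(1+s_n)$. The contribution to \eqref{eq:source} is $o(1)e^{-\gamma s_n}$ as $\eta\to0$, uniformly in $n$. This is at most $\Theta(s_n)$ for small $\eta$.
\end{proof}

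\subsection{Ahead of the front}\label{ssec:ahead}

\begin{lemma}\label{lem:ahead}
Let $n\ge1$ and $s=s_n\le s^*$, and let $j_0$ be an integer nearest to $\zeta(s)$. For every integer $l\ge1$,
\[
\Big\|\Theta(s)^{-1}v_{j_0+l}(n)+\frac l8\,e^{-l^2/4D(s+s_0)}\,\ev\Big\|\le C\big(\log(2+l)+ls_0^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(s)$, $y=j-cs$ and $y_0=j_0-cs$. Then $|y_0|\lesssim1+\log(1+s/s_0)$. By \eqref{eq:boot}, $\|v_j(n)\|\le C\Theta$ for $j\le j_0$. It therefore suffices to compute the reflected difference $v_{j_0+l}-v_{j_0-l}$.

We call a term of \eqref{eq:duh} \emph{negligible} if it has the following two properties:
\begin{itemize}
\item its reflected difference is at most $C\Theta(\log(2+l)+ls_0^{-1/2})$;
\item when $s>s_0$, its value at $j_0$ is at most $C\Theta s^{1/2}$.
\end{itemize}
Note that $\Theta\approx1$ for $s\le s_0$ and $\Theta\approx(s_0/s)^{3/2}$ for $s\ge s_0$.

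\step1 We begin with the initial datum. By its definition and Lemma \ref{lem:spec}(c), for small $\eps$ and $\eta$,
\[
v_j(0)=-\tfrac18\psi(j)\ev+p_j,\qquad\|p_j\|\lesssim e^{-|j|/\sqrt{s_0}},\qquad\sum_j\|p_{j+1}-p_j\|\lesssim1.
\]
Let $\hat v(k)=\sum_je^{ikj}v_j(0)$. Summation by parts gives
\[
\|\hat v(k)\|\lesssim\min\{s_0,k^{-2}\}\quad(|k|\le\pi),\qquad\|(I-\Pi(k))\hat v(k)\|\lesssim\min\{s_0^{1/2},|k|^{-1}\}\quad(|k|\le k_0).
\]
Let $\Psi$ be the piecewise linear interpolant of the sequence $\Pi_0v_j(0)$. Then
\begin{equation}\label{eq:Psi}
\Psi(y)=-\tfrac18\psi(y)\ev+O(e^{-|y|/\sqrt{s_0}}),
\end{equation}
and its Fourier transform is $\Pi_0\hat v(k)(2\sin(k/2)/k)^2$. By Lemma \ref{lem:spec} and \eqref{eq:symb}, the difference $(\mathcal U(n)*v(0))_j-(g_s*\Psi)(y)$ is the Fourier integral of a function bounded by a multiple of
\[
|k|e^{-k^2s/2}\min\{s_0,k^{-2}\}+2^{-n}\min\{s_0^{1/2},|k|^{-1},k^{-2}\}.
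\]
Taking the reflected difference inserts a factor $2|\sin kl|\le2\min\{1,|k|l\}$. The first term then contributes $O(\log(2+l))$ if $s\le s_0$, and $O(s_0ls^{-3/2})$ if $s>s_0$. The second contributes $O(2^{-n}\log(2+l))$. Without the factor, the integral is $O(s_0/s+2^{-n}s_0^{1/2})$. So this difference is negligible.

\step2 Call the source $r(n')$ \emph{old} if $s>s_0$ and $s_{n'}\le s/2$, and \emph{recent} otherwise. For a recent source, $\Theta(s_{n'})\lesssim\Theta$ and $|\zeta(s_{n'})-cs_{n'}-y_0|\lesssim1$. Since $g_{s'}$ is even,
\begin{equation}\label{eq:refl}
|g_{s'}(l-y')-g_{s'}(-l-y')|\lesssim|y'|\min\{s'^{-1},ls'^{-3/2}\}.
\end{equation}
By \eqref{eq:kernel} and \eqref{eq:source}, the reflected difference of all recent sources is at most
\[
C\Theta\Big(1+\sum_{i\ge1}\min\{i^{-1},li^{-3/2}\}\Big)\le C\Theta\log(2+l).
\]
Their value at $j_0$ is at most $C\Theta\sum_{i\le n}i^{-1/2}$. They are therefore negligible.

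For the old sources, put $y'=i-cs_{n'}$. Then \eqref{eq:source} gives
\begin{equation}\label{eq:old}
\sum_{\text{old}}\sum_i(1+|y'|)\|r_i(n')\|\le Cs_0,\qquad\sum_{\text{old}}\sum_is_{n'}\|r_i(n')\|\le Cs_0^{3/2}s^{1/2}.
\end{equation}
The non-Gaussian part of \eqref{eq:kernel} contributes at most $Cs_0ls^{-3/2}$ to their reflected difference, and at most $Cs_0/s$ to their value. It is negligible. What remains of \eqref{eq:duh} is
\[
H(y)=(g_s*\Psi)(y)+\sum_{\text{old}}\sum_ig_{s-s_{n'}}(y-y')\,\Pi_0r_i(n').
\]

\step3 Solving the heat equation for the odd extension of $\psi$ gives
\begin{equation}\label{eq:dipole}
(g_s*\psi)(l)-(g_s*\psi)(-l)=\Theta\,l\,e^{-l^2/4D(s+s_0)}.
\end{equation}
If $s\le s_0$, then $H=-\frac18(g_s*\psi)\ev+O(1)$ and $|y_0|\lesssim1$. Since $\psi$ is uniformly Lipschitz, the lemma follows.

Suppose that $s>s_0$. By \eqref{eq:Psi} and \eqref{eq:refl}--\eqref{eq:dipole},
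\[
H(l)-H(-l)=-\tfrac18\Theta\,l\,e^{-l^2/4D(s+s_0)}\ev+O(Cs_0ls^{-3/2}).
\]
It remains to move the center of reflection from $0$ to $y_0$. Write $H=g_s\mathbf m+H_1$, where $\mathbf m\in Y$ is the total mass of $\Psi$ and of the projected old sources. The first absolute moment of $\Psi$ is $O(s_0^{3/2})$. Together with \eqref{eq:old}, this gives
\[
\|H_1\|\le C\Theta s^{1/2},\qquad\|H_1''\|\le C\Theta s^{-1/2}.
\]
Since $\|v_{j_0}\|\le C\Theta$ and all other terms are negligible, $\|H(y_0)\|\le C\Theta s^{1/2}$. As $y_0^2\lesssim s$, it follows that $\|\mathbf m\|\le C\Theta s$. Hence $\|H''\|\le C\Theta s^{-1/2}$. Moving the center changes the reflected difference by at most $C\Theta l|y_0|s^{-1/2}\le C\Theta ls_0^{-1/2}$.
\end{proof}

We now choose $l_*$, and then $s_0$, so large that the error in Lemma \ref{lem:ahead} is a small absolute multiple of $l$ for $l\ge l_*-2$. We also require $Cm_1(l_*)^\gamma\le1$ for the constant in \eqref{eq:rem}. At all times $s_n\le s^*$, including $s_0$-independently the initial time $n=0$ by the choice of data, we obtain
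\begin{align}
|\delta|_\rho&\lesssim m_1&&(z\ge l_*),\label{eq:far}\\
\big|\delta+\tfrac18ze^{-z/2}\bar w\big|_\rho&\le\theta_1ze^{-z/2}&&(l_*\le z\le l_*+7S).\label{eq:strip}
\end{align}
Here $\theta_1$ is an absolute constant that can be taken as small as we wish. The constant in \eqref{eq:far} does not depend on $C_1$.

\subsection{Near and behind the front}\label{ssec:window}

Fix a nonnegative $\phi\in C_c^\infty(O\cap\{1<|x|<2\})$ with integral one. Put $\phi_\rho=\rho^{-3}\phi(\cdot/\rho)$ and
\[
W(X,s)=\int\phi_\rho\,w\,dx,\qquad V_1=W_1/3,\qquad V_2=-W_2/3,\qquad q_i=1-V_i.
\]
Lemma \ref{lem:traj} gives
\begin{equation}\label{eq:wW}
|w-W|_\rho\le C\eps\mu.
\end{equation}
We have $\partial_sW=\int w\,u\cdot\nabla\phi_\rho+\int\phi_\rho(G-1)w$ and $\int u\cdot\nabla\phi_\rho=0$. By \eqref{eq:wW} and Lemma \ref{lem:vertex},
\[
\partial_sW=(\Lambda-1)W+O(C\eps m_2),\qquad\Lambda=\cA\cL W+O(C\eps m_2).
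\]
Since $\Lambda_3-1\le-1+C\mu$ and $W_3=O(\eps m_2)$ initially, integration at fixed $X$ gives $|W_3|\le C\eps m_2$. Therefore
\begin{equation}\label{eq:V}
\partial_sV_1=(\cA V_2-1)V_1+O(C\eps m_2),\qquad\partial_sV_2=(\cA V_1-1)V_2+O(C\eps m_2).
\end{equation}

Define the barriers
\[
\underline q(z)=\begin{cases}1-(1-\theta)e^{\nu z},&z\le0,\\ \theta(z+e^{-z/4})e^{-z/2},&z\ge0,\end{cases}\qquad\overline q(z)=\begin{cases}2,&z\le0,\\2(1+z/8)e^{-z/2},&z\ge0.\end{cases}
\]
A direct calculation gives
\begin{equation}\label{eq:super}
-4\overline q'-\cA\overline q=e^{-z}\qquad(z>0).
\end{equation}
For $z<0$, we have $\cA\underline q\ge\theta=8\nu$. For $z>0$, let $q_\theta$ be $\underline q$ with its values on $z<0$ replaced by $\theta$. Then
\[
\cA\underline q\ge\cA q_\theta,\qquad4\underline q'+\cA q_\theta=\theta(e^{-3z/4}+e^{-z}),\qquad\underline q\,\cA q_\theta\lesssim\theta^2(1+z)^2e^{-z},
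\]
where the last constant is numerical. We fix $\theta$ so small that, as a consequence,
\begin{equation}\label{eq:sub}
4\underline q'+(1-\underline q)\cA\underline q\ge\begin{cases}\frac\theta2(1-\underline q),&z<0,\\[2pt]\frac\theta2e^{-3z/4},&z>0.\end{cases}
\end{equation}

\begin{lemma}\label{lem:window}
On $[0,s^*]$, for $z\le l_*+S$ and $i=1,2$, we have $|V_i|\le1-\underline q$ and $q_i\le\overline q$.
\end{lemma}

\begin{proof}
We prove the inequalities by induction on $n$, in the region
\[
s_n\le s\le\min\{s_{n+1},s^*\},\qquad X\le\zeta(s_n)+l_*+6S.
\]
At $s=0$ they follow from the definition of $q^*$. At a later time $s_n$, the part of the region not covered by the previous step lies in $l_*\le z\le l_*+6S$. There \eqref{eq:strip} gives
\[
\tfrac1{10}ze^{-z/2}\le q_i\le\tfrac16ze^{-z/2},
\]
which lies between the barriers.

It remains to propagate the inequalities over one step. The value of $\cA F$ at $X$ involves only points $X'\le X$, and these belong to the region. The margins in \eqref{eq:super} and \eqref{eq:sub} are bounded below there by a positive multiple of $m_2$, depending only on $l_*$. They dominate the errors in \eqref{eq:V}, and also those caused by $\zeta'=4+O(\eps+s_0^{-1})$.

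Thus $\overline V=1-\underline q(X-\zeta(s))$ is a supersolution of the inequalities
\[
\partial_s|V_1|\le(\cA|V_2|-1)|V_1|+C\eps m_2,\qquad\partial_s|V_2|\le(\cA|V_1|-1)|V_2|+C\eps m_2.
\]
Put $e(s)=\max_i\sup_X(|V_i|-\overline V)_+/\overline V$. Wherever $|V_i|>\overline V$, we have $\partial_s(|V_i|-\overline V)\le Ce\overline V$. Gr\"onwall's inequality gives $e=0$.

In particular, $|V_i|<1$ and $0<q_i<2$. Hence $q_i\le\overline q$ for $z\le0$. Moreover,
\[
\partial_sq_1=V_1\cA q_2+O(C\eps)\le\cA q_2+C\eps,
\]
and symmetrically for $q_2$. By \eqref{eq:super}, the same argument applied to $(q_i-\overline q)_+$ gives $q_i\le\overline q$.
\end{proof}

\section{Proof of Theorem A}\label{sec:end}

\noindent\textit{Step 1.} We close the bootstrap. Lemma \ref{lem:traj} improves the last two bounds in \eqref{eq:boot}. For $z\le l_*+S$, Lemma \ref{lem:window}, \eqref{eq:wW} and the bound on $W_3$ give
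\[
|\delta|_\rho\lesssim m_1,\qquad|w|_\rho\lesssim m_2.
\]
Together with \eqref{eq:far}, this shows that $|\delta(s_n)|_{m_1}\lesssim1$. For intermediate times and $z\ge l_*$, we use \eqref{eq:rem}, the boundedness of $\cT(s')$ for $s'\le S$, and the choice of $l_*$. We conclude that
\[
|\delta|_{m_1}+|w|_{m_2}\le C_0\qquad\text{on }[0,s^*],
\]
where $C_0$ is absolute and also bounds the initial values. Choose $C_1=2C_0$.

The quantities in \eqref{eq:boot} are lower semicontinuous in time. For $|\delta|_{m_1}$ and $|w|_{m_2}$, H\"older continuity gives continuity in time. For the two seminorms, \eqref{eq:pair} and \eqref{eq:chain} give upper semicontinuity from the right. Proposition \ref{prop:lwp} continues the solution as long as \eqref{eq:boot} and the resulting pointwise bound on $w$ hold. Hence the solution exists and satisfies \eqref{eq:boot} for all $s\ge0$, that is, for all $t<T$.

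\step2 From now on, constants may depend on $\eps$ and $s_0$. Let $s_f(X)=\zeta^{-1}(X_+)$ be the time at which the front reaches $X$, and put
\[
m_*(X,s)=\min\{1,e^{s_f(X)-s}\}.
\]
This is a slow weight. Behind the front, $\int|G|\,ds\lesssim1$ along each trajectory, and $X$ changes by a bounded amount. So a trajectory that is at $X$ with $z<0$ entered $\{z\le0\}$ at time $s_f(X)+O(1)$. The equation for $w$ gives $|w|\lesssim m_*$.

Choose $z_1$ so that $|w|\ge1$ for $z\ge z_1$. A trajectory that comes sufficiently close to the vertex starts in $\{z\ge z_1\}$, because $|dX/ds|\le C\eps$ and $X$ changes by a bounded amount once $z\le z_1$. From the time when $z=z_1$, we integrate $\frac d{ds}\log|w|\ge-1-|G|$. This gives
\begin{equation}\label{eq:two}
|w|\asymp m_*\qquad\text{for }|x|\le r_0.
\end{equation}

Next take a Whitney pair behind the front. From the time it entered $\{z\le0\}$, its modulus $\varpi$ has changed only by a bounded factor. In the equation for $\Delta w$, the source is now $O(\mu m_*\varpi)$. Since $\int\mu\,ds\lesssim1$, we obtain $\sn w_{m_*}\lesssim1$. By \eqref{eq:chain} and Lemma \ref{lem:edge} with $v=0$,
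\begin{equation}\label{eq:final}
|G|\lesssim m_*,\qquad\sn G_{m_*}\lesssim1.
\end{equation}

\step3 We return to the original normalization. We have
\[
\frac{m_*}{T-t}\asymp\frac1{T-t+e^{-s_f}}.
\]
Solving $\zeta(s_f)=\kappa\log(1/|x|)$ gives, for small $|x|$,
\[
e^{-s_f}\asymp|x|^b\,|\log|x||^{-b'},\qquad b=\frac\kappa c,\qquad b'=\frac3{2ac}.
\]
Since $\eps=\pi/2-\beta+O(\eps^2)$, these exponents have the stated expansions.

Now \eqref{eq:two} and \eqref{eq:final} prove (i). On compact sets away from the vertex, $m_*\lesssim T-t$. Thus \eqref{eq:final} and summation over Whitney pairs prove (ii), with $\alpha=\eps$. Finally, $z\to+\infty$ in the regime of (iii), and $|G-A|\lesssim m_1(z)+e^{-3s}$ by \eqref{eq:Gb}. This proves (iii).

We take for $\omega^*$ the vorticity corresponding to $w^*$, and choose $\eta_0$ small in terms of $\eta$ and $\eps$. \qed

\end{document}
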